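\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{enumerate}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thrm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cV}{\mathcal V}

\begin{document}
\title[Marchal's theorem for every symmetry group]{Marchal's Theorem for Every Symmetry Group of the Newtonian $n$-Body Problem in Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a symmetric action minimizer of the Newtonian $n$-body problem in $\R^2$ or $\R^3$ is collision-free unless the symmetry forces every loop to collide. The number of bodies, the masses and the finite symmetry group are arbitrary. Hence every coercive symmetry class that contains a collision-free loop contains a periodic solution. The main difficulty lies in the dihedral and polyhedral symmetries in which a time reversal pins the bodies to mirrors or to lines. There we replace Marchal's sphere by an ellipsoidal shell whose shape changes with time.

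\begin{flushleft}
Keywords: Periodic Solutions, Newtonian $n$-body Problem, Equivariant Minimizers, Marchal's Theorem, Collisions.
\end{flushleft}
\end{abstract}
\maketitle

\section{Introduction and Main Results}

Since Chenciner and Montgomery \cite{CM} proved the existence of the figure-eight, minimizing the action among symmetric loops has been a main source of periodic solutions of the $n$-body problem. The obstacle is that collisions have finite action. Marchal \cite{Ma,Ch} showed, by averaging over displacements of one body, that minimizers with fixed ends have no interior collisions. Ferrario and Terracini \cite{FT} carried this over to symmetric loops when the group has the rotating circle property. Many natural groups lack this property, the full group of the figure-eight among them. They have been treated one family at a time, by level estimates or special deformations, as in the work of Fusco, Gronchi and Negrini \cite{FGN} on polyhedral symmetry and of Wang and Zhang \cite{WZ} on dihedral symmetry. We show that in the plane and in space no condition on the group is needed.

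Let $d\in\{2,3\}$ and $n\geq2$, and let $m_1,\dots,m_n$ be positive masses. We give the space
$\cX=\{x\in(\R^d)^n:\sum m_ix_i=0\}$
the inner product $\langle x,y\rangle=\sum m_i\,x_i\cdot y_i$, and we write $x_{ij}=x_i-x_j$. Newton's equations are
\begin{equation}\label{NE}
\ddot x=\nabla U(x),\qquad U(x)=\sum_{i<j}\frac{m_im_j}{|x_{ij}|}.
\end{equation}
Their $T$-periodic solutions are the collision-free critical points of
\[
\cA(x)=\int_0^T\cL(x)\,dt,\qquad \cL(x)=\tfrac12\|\dot x\|^2+U(x),
\]
on $\Lambda=H^1(\R/T\mathbb Z,\cX)$.

A \emph{symmetry group} is a finite group $G$ with three actions: an orthogonal action $\rho$ on $\R^d$, an isometric action $\tau$ on the time circle, and a mass-preserving action $i\mapsto gi$ on the indices. It acts on configurations by $(gx)_{gi}=\rho(g)x_i$. The equivariant loops form the space
\[
\Lambda_G=\{x\in\Lambda:\ x(\tau(g)t)=gx(t)\ \text{for all }g,t\}.
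\]
By the principle of symmetric criticality \cite{Pa}, a collision-free critical point of $\cA|_{\Lambda_G}$ solves (\ref{NE}). The group is \emph{bound to collisions} if every loop in $\Lambda_G$ has a collision. The subgroup $K=\ker\tau$ is the \emph{core}. Equivariant loops take their values in its fixed space $\cX^K$.

It is natural to ask whether being bound to collisions is the only reason for a minimizer to collide. For three bodies the answer is yes, by the classifications of Barutello, Ferrario and Terracini \cite{BFT} in the plane and of Ferrario \cite{Fe1} in space. For general $n$, the theorem of \cite{FT} requires each maximal time-isotropy subgroup to have the rotating circle property or to fix all indices. Ferrario \cite{Fe2} added the case of an isotropy group of rotations that has a free orbit of colliding bodies. See \cite{BBC} for a recent account, and \cite{Chen,Sh,Yu} for methods adapted to particular boundary conditions. Our main theorem answers the question for all $n$ and all groups.

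\begin{thrm}\label{main}
Let $d\in\{2,3\}$, and let $G$ be any finite symmetry group that is not bound to collisions. Then every minimizer of $\cA$ on $\Lambda_G$ is collision-free, and so is a periodic solution of \textup{(\ref{NE})}. A minimizer exists if and only if $\cX^G=\{0\}$.
\end{thrm}

The proof is local in time, so it also applies to local minimizers. Call a pair $i\neq j$ a \emph{wall} if the linear map $x\mapsto x_{ij}$ has rank one on $\cX^K$. The absence of walls is the symmetric form of the assumption $d\geq2$ in Marchal's theorem. It is automatic when $\cX^G=\{0\}$ and $G$ is not bound to collisions.

\begin{thrm}\label{local}
Let $d\in\{2,3\}$. Suppose that $G$ is not bound to collisions and has no walls. Then every $H^1$-local minimizer of $\cA|_{\Lambda_G}$ with finite action is collision-free.
\end{thrm}

As an illustration we return to the setting of \cite{WZ}. Let $D_l\subset SO(3)$ be generated by the rotation through $2\pi/l$ about the vertical axis and the half-turn about the first coordinate axis. Let $\hat R_s$ be the reflection in the vertical plane $P_s$ at angle $s\pi/l$ from that axis.

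\begin{cor}\label{dihedral}
Let $l\geq2$ and $s,h\geq1$ be integers with $l\mid sh$, and suppose that $s$ or $l$ is odd. For any masses $\mu_1,\dots,\mu_p>0$, the $2lp$-body problem has a collision-free $T$-periodic solution made of the bodies $Ru_a(t)$ of mass $\mu_a$ $(R\in D_l,\ 1\le a\le p)$, with
\[
u_a(-t)=\hat R_0u_a(t),\qquad u_a(T/h-t)=\hat R_su_a(t),
\]
and with $u_a(0)$ and $u_a(T/2h)$ strictly on opposite sides of the horizontal plane.
\end{cor}

These are the symmetric and topological conditions of \cite{WZ}, where $p=1$ and a level estimate restricts $s$ to be of order at most $l/\log l$.

\begin{remark}\label{fail}
The averaging arguments of \cite{Ma,FT,Fe2} add a constant displacement to a parabolic ejection orbit. Such displacements do not handle every ejection orbit. Take twelve bodies that form one orbit of the tetrahedral rotation group, whose half-turn axes are the coordinate axes. Let a time reversal pin one body to the line $\R(1,1,0)$ at $t=0$, and let this body be ejected along $(1,-1,0)$, so that the bodies form a cuboctahedron. Then every admissible nonzero displacement drives it through a coordinate axis, and the action becomes infinite.

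We therefore let the displacement change with time. It starts on the prescribed line or mirror and opens up into an ellipsoidal shell. The kinetic cost is recovered by moving the center of the shell at constant speed, in place of the law $t^{2/3}$.
\end{remark}

\begin{remark}
Our estimates use the Newtonian exponent and $d\le3$. We make no claim about minimizers under homotopy constraints, or about local minimizers in classes with walls. A class that has walls and is not bound to collisions has no global minimizer.
\end{remark}

\section{Coercivity}

The criterion $\cX^G=\{0\}$ in the next proposition is due to Ferrario and Terracini \cite{FT}.

\begin{prop}\label{coercive}
Suppose that $G$ is not bound to collisions. If $\cX^G=\{0\}$, then $\cA$ attains its infimum on $\Lambda_G$ and there are no walls. If $\cX^G\neq\{0\}$, the infimum is not attained.
\end{prop}

\begin{proof}
The time average of an equivariant loop lies in $\cX^G$. If $\cX^G=\{0\}$, Wirtinger's inequality shows that $\cA|_{\Lambda_G}$ is coercive. It is also weakly lower semicontinuous, so it has a minimizer. Let $z\in\Lambda_G$ be collision-free. If $(i,j)$ were a wall, $z_{ij}(t)$ would stay on an open half-line, and its average would not be zero.

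Now let $0\neq u\in\cX^G$ and $\cA(x)<\infty$. In $\cA(x+\kappa u)$ the terms with $u_{ij}\ne0$ tend to zero as $\kappa\to\infty$, and the other terms do not depend on $\kappa$. So $x$ is not a minimizer.
\end{proof}

Thus Theorem \ref{main} follows from Theorem \ref{local}.

\begin{proof}[Proof of Corollary \ref{dihedral}]
Since $\hat R_{s+l}=\hat R_s$, we may assume that $s$ is odd. Let $Q$ be the half-turn about the horizontal line $L$ at angle $s\pi/2l$. This line is not an axis of $D_l$. Both $Q$ and $\hat R_0$ normalize $D_l$, and $Q\hat R_0Q=\hat R_s$, so that $(Q\hat R_0)^{2h}=1$. Hence the conditions
\[
u_a(-t)=\hat R_0u_a(t),\qquad u_a(T/2h-t)=Qu_a(t)
\]
define a finite symmetry group $G$ with core $D_l$. We have $\cX^G=\{0\}$ because $P_0\cap L=\{0\}$. Paths from $P_0$ to $L$ that lie on distinct concentric spheres and avoid the axes give a collision-free loop. So Theorem \ref{main} gives a solution.

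This solution satisfies $u_a(T/h-t)=Q\hat R_0Qu_a(t)$. The height of $u_a(0)$ is not zero, because the horizontal line through the origin in $P_0$ is an axis of $D_l$. Finally, $u_a(T/2h)=Qu_a(0)$ has the opposite height.
\end{proof}

\section{Estimates on Collisions and the Proof of Theorem \ref{local}}

We first reduce the theorem to a statement about one parabolic ejection orbit. Section \ref{shells} collects estimates for ellipsoidal shells, and Sections \ref{cyclic}--\ref{lines} construct the deformations.

\subsection{Blow-up}

A \emph{symmetric cluster} is a set $\mathbf k$ of at least two bodies, together with finite groups $K\subset H$ of index at most two, acting on $\R^d$ and on $\mathbf k$ as above. Let $\cY$ and $\cV$ be the subspaces of $(\R^d)^{\mathbf k}$ fixed by $K$ and by $H$. We require that $\cV$ contain a collision-free configuration $z$, and that no map $x\mapsto x_{ij}$ have rank one on $\cY$.

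Let $s\in\cY$ be collision-free. A path $y\in H^1_{loc}([0,\infty),\cY)$ is \emph{admissible} if $y(0)\in\cV$ and $y(t)-t^{2/3}s$ is constant for large $t$. Its \emph{excess} is
\[
\cE_s(y)=\int_0^\infty\big[\cL(y)-\cL(t^{2/3}s)\big]\,dt\in(-\infty,+\infty],
\]
where $\cL$ is the Lagrangian of the cluster. The integrand is $O(t^{-4/3})$ at infinity.

\begin{prop}\label{key}
For every symmetric cluster in $\R^2$ or $\R^3$ the following hold.
\begin{enumerate}[(a)]
\item If $s\in\cY$ is collision-free and $\nabla U(s)=-\frac29s$, then some admissible path has $\cE_s(y)<0$.
\item If $H=K$, there is a bounded random vector $\delta\in\cY$ such that $\Ex\,\cE_s(t^{2/3}s+\delta)<0$ for every collision-free $s\in\cY$.
\end{enumerate}
\end{prop}

The passage from this proposition to Theorem \ref{local} follows the blow-up method of \cite{FT}. A collision configuration divides the bodies into clusters. Write $x=c+q$, where $c_i$ is the center of mass of the cluster containing $i$. This splitting is orthogonal. Write $U(x)=U_0(q)+U_1(x)$, where $U_0$ collects the pairs inside the clusters. We use the classical collision asymptotics, summed over the clusters.

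\begin{lem}[\cite{Sp}; {\cite[Proposition 6.25]{FT}}]\label{sperling}
Let $x$ be a collision-free solution on $(0,\epsilon)$ that tends to a collision configuration as $t\to0$. Then there is $\kappa>0$ such that
\[
\|q\|^2\sim\kappa t^{4/3},\qquad \langle q,\dot q\rangle\sim\tfrac23\kappa t^{1/3},\qquad
\tfrac12\|\dot q\|^2\sim U_0(q)\sim\tfrac29\kappa t^{-2/3}.
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{local}, given Proposition \ref{key}]
Suppose that a local minimizer $x$ has collisions. The collision times form a closed null set, and $x$ solves (\ref{NE}) outside it. Choose a collision time with the least number of colliding pairs, and call it $0$. Let $G_0$ be its stabilizer in $G$. It acts on time by $t\mapsto\pm t$ and preserves the splitting $x=c+q$ defined by $x(0)$. On a short interval $(-\epsilon,\epsilon)$ the function $U_1$ is smooth near $x(t)$, and by our choice $x(t)$ has a collision exactly when $q(t)=0$. Every $G_0$-equivariant variation supported in this interval extends to a variation in $\Lambda_G$.

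\emph{Step 1: the collision is isolated.} Use the variations $q(t+\lambda\varphi(t))$ with $\varphi\in C_c^\infty(0,\epsilon)$, extended equivariantly. They show that $e_0=\frac12\|\dot q\|^2-U_0(q)$ has distributional derivative $\langle\nabla U_1,\dot q\rangle\in L^2$. So $e_0$ is bounded on $(0,\epsilon)$. At collision-free times,
\[
\frac{d^2}{dt^2}\|q\|^2=4e_0+2U_0(q)+2\langle\nabla U_1,q\rangle,
\]
which is positive if $\epsilon$ is small. Hence $q$ cannot vanish at both ends of a collision-free subinterval of $[0,\epsilon)$, and $(0,\epsilon)$ contains no collision. The same holds for $(-\epsilon,0)$.

\emph{Step 2: the limit.} Lemma \ref{sperling} gives $\|\dot q-2q/(3t)\|=o(|t|^{-1/3})$. It also shows that $|t|^{-2/3}q$ and $U_0(|t|^{-2/3}q)$ are bounded. So along a sequence $\lambda\to0$ the paths $q^\lambda(t)=\lambda^{-2/3}q(\lambda t)$ converge in $C^1_{loc}(\R\setminus\{0\})$ to a $G_0$-equivariant path
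\[
\bar q(t)=|t|^{2/3}s^\pm\quad(\pm t>0),\qquad U_0(s^\pm)<\infty.
\]
Passing to the limit in (\ref{NE}) gives $\nabla U_0(s^\pm)=-\frac29s^\pm$. Put $\cL_0(q)=\frac12\|\dot q\|^2+U_0(q)$. Since $\cL_0(q^\lambda)\le C|t|^{-2/3}$, the $\cL_0$-actions converge on bounded intervals.

\emph{Step 3: a better path.} Let $\mathbf k$ be a cluster with at least two bodies, and let $K_{\mathbf k}\subset H_{\mathbf k}$ be its stabilizers in $K$ and in $G_0$. These data form a symmetric cluster. Indeed, a collision-free loop of $\Lambda_G$, evaluated at time $0$, supplies $z$. Also, up to a translation, every $K_{\mathbf k}$-fixed configuration of $\mathbf k$ is the restriction of an element of $\cX^K$, so there is no pair of rank one.

If $H_{\mathbf k}\neq K_{\mathbf k}$, take the path of Proposition \ref{key}(a) for $t\geq0$ and extend it to $t<0$ by symmetry. If $H_{\mathbf k}=K_{\mathbf k}$, apply (b) to both $s^+$ and $s^-$, and choose a value of $\delta$ for which the sum of the two excesses is negative. In either case we get an $H_{\mathbf k}$-equivariant path on $\R$ with negative excess. Subtracting its center of mass does not increase the excess. Transport this path to the clusters $g\mathbf k$, $g\in G_0$, and leave the other clusters on $\bar q$.

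For large $|t|$ the resulting path differs from $\bar q$ by constants. Cut these off linearly on $R\le|t|\le2R$. This changes the excess by $O(R^{-1/3})$. For large $R$ we obtain a $G_0$-equivariant path $y$, equal to $\bar q$ for $|t|\ge2R$, with $\int_\R[\cL_0(y)-\cL_0(\bar q)]\,dt=-a<0$.

Let $y^\lambda$ equal $y$ for $|t|\le2R$ and $q^\lambda$ for $|t|\geq2R+1$, and let it interpolate linearly between $\bar q$ and $q^\lambda$ in between. The path $c(t)+\lambda^{2/3}y^\lambda(t/\lambda)$ tends to $x$ in $H^1$. Its action on $(-\epsilon,\epsilon)$ differs from that of $x$ by $\lambda^{1/3}(-a+o(1))+O(\lambda)<0$. This contradicts local minimality.
\end{proof}

The rest of the paper proves Proposition \ref{key}. It is enough to find a random admissible path with negative mean excess.

We begin with a reduction. Let $E\subset\R^d$ be spanned by all positions $x_i$ with $x\in\cY$. It is $H$-invariant, and $\dim E\geq2$ because there are no walls. Since $z$ is collision-free, an element of $H$ fixes the index $i$ exactly when it fixes the point $z_i$. So we may replace the groups by their images and assume $K\subset H\subset O(E)$. We write $K_i$ and $H_i$ for the stabilizers of $i$.

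Every $k\neq1$ in $K$ moves some index, since otherwise it would fix all of $E$. Hence $K$ contains no reflection $k$: a pair $(i,ki)$ would be a wall. By the classification of finite subgroups of $O(2)$ and $O(3)$, two cases remain.
\begin{enumerate}[(I)]
\item $K$ is cyclic, generated by a rotation or (if $\dim E=3$) by a rotatory reflection.
\item $E=\R^3$, and $K$ is $D_l$ $(l\ge2)$ or one of the tetrahedral, octahedral and icosahedral rotation groups $\mathcal T,\mathcal O,\mathcal I$.
\end{enumerate}

\subsection{Potentials of Ellipsoidal Shells}\label{shells}

From now on $\eta$ is uniformly distributed on the unit sphere of $\R^3$. For an invertible $3\times3$ matrix $M$, the law of $M\eta$ is the equilibrium distribution on an ellipsoid. Put $Q=MM^T$. The classical formula for its potential \cite[Chapter VII]{Ke} gives
\begin{equation}\label{shell}
\Ex\frac1{|c+M\eta|}\le\frac12\int_\mu^\infty\frac{du}{\sqrt{\det(Q+u)}},\qquad
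\mu=\min\{u\geq0:\ Q+u\geq cc^T\}.
\end{equation}
Equality holds for invertible $M$, and the inequality for singular $M$ follows from Fatou's lemma. Marchal's sphere and disc are the cases in which $Q$ has eigenvalues $(1,1,1)$ and $(1,1,0)$.

On $[0,1]$ let $d\nu_3=dz$ and $d\nu_2=dz/\sqrt{1-z^2}$. For $A\geq B>0$ and $k=2,3$ define
\[
w_k(r;A,B)=\int_{\{rz\le m(z)\}}\frac{d\nu_k(z)}{m(z)},\qquad m(z)=\sqrt{B^2+(A^2-B^2)z^2}.
\]
Put $B_3=B$ and $B_2=0$. The substitution $u=B^2(z^{-2}-1)$ gives
\begin{equation}\label{wu}
w_k(r;A,B)=\frac12\int_{(r^2-A^2)_+}^\infty\frac{du}{\sqrt{(A^2+u)(B^2+u)(B_k^2+u)}}.
\end{equation}

\begin{lem}\label{compare}
Suppose that the eigenvalues of $Q$, in decreasing order, are at least $A^2,B^2,B_k^2$. Then $\Ex|c+M\eta|^{-1}\le w_k(0;A,B)$ for all $c$. If moreover $c\cdot Qc\le A^2|c|^2$, then $\Ex|c+M\eta|^{-1}\le w_k(|c|;A,B)$.
\end{lem}

\begin{proof}
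Compare (\ref{shell}) with (\ref{wu}). In the second case, testing $Q+\mu\geq cc^T$ on $c$ gives $\mu\geq|c|^2-A^2$.
\end{proof}

We need two time integrals:
\begin{align*}
\Gamma_k(A,B)&=\int_0^\infty\big[t^{-2/3}-w_k(t^{2/3};A,B)\big]\,dt,\\
\Omega_k(r;A,B)&=-\frac3r+\int_1^\infty\Big[w_k(rt^{2/3};A,B)-\frac1{rt^{2/3}}\Big]\,dt.
\end{align*}
Consider a pair whose unperturbed distance is $rt^{2/3}$. Its mean excess will be bounded by its mean potential integrated over $[0,1]$, plus $\Omega_k(r;A,B)$. We also put
\[
\beta=\int_0^{\pi/2}\sqrt{\cos\theta}\,d\theta=1.1981\ldots
\]

\begin{lem}\label{basic}
The following hold, with the arguments $A,B$ omitted in \textup{(i)} and \textup{(ii)}.
\begin{enumerate}[(i)]
\item For $r\le A$, $\ \Omega_k(r)=-w_k(0)-\Gamma_k\,r^{-3/2}$.
\item For $r\geq A$, $\ 0\le3+r\Omega_k(r)\le(A/r)^2\big(3+A\Omega_k(A)\big)$.
\item $\Gamma_3(A,A)=2\sqrt A$ and $\Gamma_2(A,A)=\beta\sqrt A$. For $a\geq1$ and $X=a^2-1$,
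\[
\Gamma_3(a,1)\geq2-\tfrac2{21}X-\tfrac27(\sqrt a-1),\qquad
\Gamma_2(a,1)\geq\beta\big[1-\tfrac1{10}X-\tfrac35(\sqrt a-1)\big].
\]
\item $\Omega_3(r;A,A)\le-3/\max(A,r)$ and $\Omega_2(r;A,A)\le-2.768/\max(A,r)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The function $w_k$ is constant on $[0,A]$. Now rescale $t$.

(ii) For $r\geq A$, the substitution $A^2+u=r^2/v^2$ in (\ref{wu}) gives
\[
rw_k(r)=\int_0^1\Big(1-\frac{(A^2-B^2)v^2}{r^2}\Big)^{-1/2}\Big(1-\frac{(A^2-B_k^2)v^2}{r^2}\Big)^{-1/2}dv.
\]
So $g(r)=rw_k(r)-1$ is a power series in $r^{-2}$ with nonnegative coefficients and no constant term. It remains to note that $3+r\Omega_k(r)=\int_1^\infty g(rt^{2/3})\,t^{-2/3}dt$.

(iii) By Fubini's theorem,
\[
\int_0^Nw_k(t^{2/3})\,dt=\int\min\{N,(m/z)^{3/2}\}\,\frac{d\nu_k}{m}.
\]
Letting $N\to\infty$ we get $\Gamma_3(1,1)=2$ and, by an integration by parts,
\[
\Gamma_2(1,1)=2-\int_0^1z^{-3/2}\big[(1-z^2)^{-1/2}-1\big]dz=\beta.
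\]
Scaling gives $\Gamma_k(A,A)$. In the same way,
\[
\Gamma_k(a,1)=\Gamma_k(1,1)-\int\big[(1+Xz^2)^{1/4}-1\big]z^{-3/2}\,d\nu_k.
\]
The function $y\mapsto((1+y)^{1/4}-1)/y=\frac14\int_0^1(1+vy)^{-3/4}dv$ is convex. Bounding it by its chord over $[0,X]$ gives
\[
(1+Xz^2)^{1/4}-1\le\tfrac14Xz^2(1-z^2)+(\sqrt a-1)z^4.
\]
The integrals of $z^{1/2}$ and $z^{5/2}$ are $\frac23$ and $\frac27$ for $\nu_3$, and $\beta$ and $\frac35\beta$ for $\nu_2$. This proves (iii).

(iv) By (i) and (iii), $\Omega_k(r;A,A)$ increases on $(0,A]$, and $A\Omega_k(A;A,A)$ equals $-3$ for $k=3$ and $-\pi/2-\beta$ for $k=2$. For $r\geq A$ use (ii).
\end{proof}

In particular we recover Marchal's estimate. If $Q$ has eigenvalues $(A^2,A^2,A^2)$ or $(A^2,A^2,0)$, then for every $c\neq0$
\begin{equation}\label{marchal}
\int_0^\infty\Big[\Ex\frac1{|t^{2/3}c+M\eta|}-\frac1{t^{2/3}|c|}\Big]dt\le-\beta A^{1/2}|c|^{-3/2}.
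\end{equation}

The next two lemmas concern a prolate shell with semi-axes $2,1,1$. They are used only in Section \ref{lines}.

\begin{lem}\label{om3}
For all $r>0$, $\ \Omega_3(r;2,1)\le-1.61+0.09\,r^2$.
\end{lem}

\begin{proof}
We have $w_3(0;2,1)=\log(2+\sqrt3)/\sqrt3>0.76$, and $\Gamma_3(2,1)>1.59$ by Lemma \ref{basic}(iii). The function $0.76+1.59r^{-3/2}+0.09r^2$ decreases on $(0,2]$ and exceeds $1.68$ at $r=2$. This settles $r\le2$, and it gives $\Omega_3(2)<-1.32$. For $r\geq2$, Lemma \ref{basic}(ii) gives $\Omega_3(r)\le-2.64/r$. Finally,
$2.64/r+0.09r^2\geq3(1.32^2\cdot0.09)^{1/3}>1.61$.
\end{proof}

\begin{lem}\label{om2}
Let $1\le a\le2$, $X=a^2-1$ and $0<r^2\le3-\frac34X$. Then $\Omega_2(r;a,1)<-1.65$.
\end{lem}

\begin{proof}
Gauss's formula for the arithmetic-geometric mean gives $w_2(0;a,1)\geq\pi/(1+a)$.

\emph{The case $a\le3/2$.} By scaling, $3+a\Omega_2(a;a,1)=3+\Omega_2(1;1,1/a)$. By (\ref{wu}) this increases with $a$. At $a=3/2$, Lemma \ref{basic} bounds it by $3-1.884-0.723<0.4$. If $r\le3/2$, parts (i) and (ii) of that lemma give $-\Omega_2\geq2.6/\max(a,r)>1.7$. If $r>3/2$, we use (ii) and $a^2\le5-\frac43r^2$ to get
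\[
-\Omega_2\geq\frac3r-\frac{0.4\,a^2}{r^3}\geq\frac{53}{15\,r}-\frac2{r^3}.
\]
The right side decreases on $[3/2,\sqrt3]$ and equals $43/(15\sqrt3)>1.655$ at $\sqrt3$.

\emph{The case $a\geq3/2$.} Put $Y=3-\frac34X$, so that $r^2\le Y<a^2$. Tangent lines at $X=2.4$ and at $X=2.24$ give
\[
\sqrt a\le1.12+0.1X,\qquad \frac\pi{1+a}\geq1.37-0.112X.
\]
Hence $\Gamma_2(a,1)\geq0.345+0.255Y$ and $w_2(0;a,1)\geq0.922+0.149Y$. With $L=\log Y$, Lemma \ref{basic}(i) gives
\begin{align*}
-\Omega_2&\geq0.922+0.149\,Y+0.345\,Y^{-3/4}+0.255\,Y^{1/4}\\
&\geq1.671-0.046L+0.0745L_+^2>1.66.
\end{align*}
Here we used $Y^p\geq1+pL$ and $Y\geq1+L+\frac12L_+^2$.
\end{proof}

\subsection{Collisions with a Cyclic Core}\label{cyclic}

We prove Proposition \ref{key} in case (I). Translate $z$ so that its center of mass is zero. We claim that there is an $H$-invariant plane $\Pi\subset E$ on which $K$ acts by rotations, and whose orthogonal projection $P$ satisfies $Pz\neq0$.

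If $\dim E=2$, take $\Pi=E$. If $\dim E=3$ and $K$ contains a nontrivial rotation, take the plane orthogonal to its axis. Then $Pz\neq0$ because this rotation moves an index. In the remaining case $K\subset\{\pm1\}$. Each $h\in H$ has $h^2\in K$ and $\det h^2=1$, so $h^2=1$. Thus $H$ is diagonal in some orthonormal basis, and one of the coordinate planes will do. This proves the claim.

Identify $\Pi$ with $\mathbb C$ and put $\zeta=\eta_1+\sqrt{-1}\,\eta_2$. Then (\ref{marchal}) applies to a displacement $\zeta u$ with $u\in\Pi$, and $A=|u|$.

If all of $H$ acts on $\Pi$ by rotations, then $\delta=\zeta Pz$ lies in $\cV$. Some $Pz_{ij}$ is nonzero, so (\ref{marchal}) gives $\Ex\,\cE_s(t^{2/3}s+\delta)<0$. This is the situation of \cite{FT}, and it includes (b).

Suppose now that $H\setminus K$ acts on $\Pi$ by reflections. If $Ps=0$, the displacement $Pz\in\cV$ is orthogonal to every $s_{ij}$. It increases some distances and decreases none, so its excess is negative. We may therefore assume that $I=\|Ps\|^2>0$. In this case we use Marchal's disc in a turning frame.

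\begin{lem}\label{gauss}
There is a centered Gaussian vector $\xi\in\cV$, with all $\xi_i\in\Pi$, such that $\Ex\|\xi\|^2=I$ and $\Ex|\xi_{ij}|^2\geq\frac14|Ps_{ij}|^2$ for all $i,j$.
\end{lem}

\begin{proof}
For an $H$-orbit $O$ of indices, let $r_O^2$ be the mean of $|Ps_i|^2$ over $O$. Since $O$ consists of one or two $K$-orbits, $|Ps_i|^2\le2r_O^2$ on $O$. Fix $i\in O$. If $K_i$ acts nontrivially on $\Pi$, then $r_O=0$ and we put $\xi_i=0$. Otherwise the subspace of $\Pi$ fixed by $H_i$ is a line or all of $\Pi$. Let $\xi_i$ be an isotropic Gaussian vector in it with $\Ex|\xi_i|^2=r_O^2$. Put $\xi_{hi}=h\xi_i$, and make different orbits independent. Then $\Ex\|\xi\|^2=I$.

If $i\in O$ and $j\in O'\neq O$, then $\Ex|\xi_{ij}|^2=r_O^2+r_{O'}^2\geq\frac14|Ps_{ij}|^2$. If $j=ki$ with $k\in K$, then $k$ acts on $\Pi$ as a complex number, and $\Ex|\xi_{ij}|^2=|1-k|^2r_O^2\geq\frac12|Ps_{ij}|^2$. Finally let $j=hi\notin Ki$. Then $H_i=K_i$, so $\xi_i$ is isotropic in $\Pi$, and $h$ acts on $\Pi$ as a reflection. Hence
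$\Ex|\xi_{ij}|^2=2r_O^2=|Ps_i|^2+|Ps_j|^2\geq\frac12|Ps_{ij}|^2$.
\end{proof}

Take $\xi$ independent of $\zeta$. Write $\zeta=\pm|\zeta|e^{\sqrt{-1}\varphi}$, where $\varphi$ is uniform on $[-\frac\pi2,\frac\pi2]$ and independent of $|\zeta|$. Let $R_\theta$ rotate $\Pi$ through $\theta$ and fix $\Pi^\perp$. It commutes with $K$ and preserves $U$. For a Lipschitz function $\chi$ with compact support in $[0,\infty)$ and $\chi(0)=1$, put
\[
y(t)=R_{-\varphi\chi(t)}\big(t^{2/3}s+\zeta\xi\big).
\]
This path is admissible, because $y(0)=\pm|\zeta|\xi\in\cV$.

We have $\Ex\varphi^2=\pi^2/12$ and $\Ex|\zeta|^2=\frac23$, and terms linear in $\xi$ have mean zero. So the mean kinetic excess is
\[
\frac{\pi^2I}{24}\int_0^\infty\dot\chi^2\,\big(t^{4/3}+\tfrac23\big)\,dt.
\]
Its infimum over $\chi$ equals
\[
\frac{\pi^2I}{24}\Big(\int_0^\infty\frac{dt}{t^{4/3}+2/3}\Big)^{-1}=\frac{\pi\sqrt2}{36}\Big(\frac23\Big)^{1/4}I<0.112\,I.
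\]

A standard normal variable $g$ has $\Ex|g|^{1/2}=2^{1/4}\Gamma(3/4)/\sqrt\pi>0.82$. By concavity of the fourth root, every centered Gaussian vector $u$ therefore has $\Ex|u|^{1/2}\geq0.82\,(\Ex|u|^2)^{1/4}$. By (\ref{marchal}) and Lemma \ref{gauss}, the mean potential excess is at most
\[
-\frac{0.82\,\beta}{\sqrt2}\sum_{i<j}m_im_j\frac{|Ps_{ij}|^{1/2}}{|s_{ij}|^{3/2}}
\le-0.69\sum_{i<j}m_im_j\frac{|Ps_{ij}|^2}{|s_{ij}|^3}.
\]
The last sum is $-\langle\nabla U(s),Ps\rangle=\frac29I$. So the mean potential excess is below $-0.15\,I$, and $\Ex\,\cE_s(y)<0$ for a suitable $\chi$. This completes case (I).

\subsection{Collisions with a Dihedral or Polyhedral Core}\label{poly}

We turn to case (II). Here $K$ fixes no nonzero vector, so every $K$-orbit in $\R^3$ has sum zero. If the fixed space of some $K_i$ were a line, a pair $(i,ki)$ would be a wall. So each body either stays at the origin or has $K_i=1$.

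Suppose first that $H\subset SO(3)$ and that some body has $H_i=1$. Put $\delta_{hi}=h\eta$ for $h\in H$, and $\delta_j=0$ for the other bodies. For rotations $h\neq h'$ the matrix $h-h'$ has singular values $(A,A,0)$ with $A>0$. So (\ref{marchal}) applies to every pair that is affected, and the mean excess is negative. This is the argument of \cite{Fe2}, and it proves (b).

For (a), choose a body $i$ with $|s_i|$ maximal and put $e=s_i$. Then $K_i=1$, so $H_i$ has order at most two, and it fixes $z_i\neq0$. Three cases remain:
\begin{enumerate}[1.]
\item $H_i$ is generated by a reflection;
\item $H_i=1$, and $H\setminus K$ consists of matrices of determinant $-1$;
\item $H_i$ is generated by a half-turn.
\end{enumerate}
We move only the orbit of $i$. The body $ki$, $k\in K$, follows $kx(t)$, where $x$ is a random path in $\R^3$. It is affine on $[0,1]$, and $x(t)-t^{2/3}e$ is constant for $t\geq1$.

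In each case the mean kinetic excess will be zero. To check this one uses $\int_0^1|\frac{d}{dt}t^{2/3}e|^2dt=\frac43|e|^2$. The equation $\nabla U(s)=-\frac29s$ is not needed, and the kinetic and potential terms are estimated separately. So we may rescale $s$ as we please.

The pairs formed with a body that is not moved give the \emph{outer terms}
\[
J(p)=\int_0^\infty\Big[\Ex\frac1{|x(t)-t^{2/3}p|}-\frac1{t^{2/3}|e-p|}\Big]dt,\qquad p=s_j,\quad|p|\le|e|.
\]
Let $k\in K$ be a rotation through $\theta_k\in(0,2\pi)$ about the unit vector $\omega_k$. Then $|x-kx|=2\sin(\theta_k/2)\,|P_{\omega_k}x|$, where $P_\omega$ is the projection on $\omega^\perp$. So the pairs inside the $K$-orbit contribute a positive multiple of
\begin{equation}\label{inner}
\sum_{k\neq1}\frac{J^*(\omega_k)}{2\sin(\theta_k/2)},\qquad
J^*(\omega)=\int_0^\infty\Big[\Ex\frac1{|P_\omega x(t)|}-\frac1{t^{2/3}|P_\omega e|}\Big]dt.
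\end{equation}
We call the $J^*(\omega)$ \emph{inner terms}. On $[0,1]$ we always bound the potential of a shell by its value at the center. On $[1,\infty)$ we use the second part of Lemma \ref{compare}.

\subsubsection{The body is pinned to a mirror}
Let $\nu$ be the unit normal of the mirror, and normalize $|e|=1$. Put
\[
x(t)=\begin{cases}te+\eta-(1-t)(\eta\cdot\nu)\nu,&t\le1,\\ t^{2/3}e+\eta,&t\geq1.\end{cases}
\]
Then $x(0)$ lies in the mirror, so the path is admissible. On $[0,1]$ we have $\Ex|\dot x|^2=1+\frac13$, so the mean kinetic excess is zero.

For $t\le1$ the matrix $Q$ has eigenvalues $(1,1,t^2)$, and (\ref{shell}) bounds the potential by $\arccos t/\sqrt{1-t^2}$. The integral of this over $[0,1]$ is $\pi^2/8$. Since $|e-p|\le2$, Lemma \ref{basic}(iv) gives $J(p)\le\pi^2/8-3/2<0$.

After projection on $\omega^\perp$ the eigenvalues are at least $(1,t^2,0)$, and
\[
\int_0^1w_2(0;1,t)\,dt=\int_0^{\pi/2}\frac{\operatorname{arsinh}(\tan\theta)}{\sin\theta}\,d\theta=\int_0^\infty\frac{u\,du}{\sinh u}=\frac{\pi^2}4.
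\]
Hence $J^*(\omega)\le\pi^2/4-2.768<0$. So the mean excess is negative.

\subsubsection{Two orbits are exchanged}
Fix $h_0\in H\setminus K$ and put $e'=h_0^{-1}s_{h_0i}$. Then $s_{hi}=he'$ for all $h\in H\setminus K$. Let these bodies follow $hx'(t)$. The path is admissible if $x(0)=x'(0)$. Normalize $|e|^2+|e'|^2=3$ and put
\[
x(t)=\begin{cases}te+2\eta,&t\le1,\\ t^{2/3}e+2\eta,&t\geq1,\end{cases}
\qquad
x'(t)=\begin{cases}te'+(2-t)\eta,&t\le1,\\ t^{2/3}e'+\eta,&t\geq1.\end{cases}
\]
On $[0,1]$ we have $\Ex(|\dot x|^2+|\dot x'|^2)=4=\frac43\cdot3$, so the mean kinetic excess is zero.

Both shells are spheres. We have $|e-p|\le2\sqrt3$ and $|e'-p|\le\sqrt6$, and $|e|,|e'|\le\sqrt3$. By Lemma \ref{basic}(iv), the outer terms of $x$ and $x'$ are at most $\frac12-\frac3{2\sqrt3}$ and $1-\frac3{\sqrt6}$. Their inner terms are at most $\frac\pi4-\frac{2.768}2$ and $\frac\pi2-\frac{2.768}{\sqrt3}$. All four numbers are negative.

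The pairs between the two orbits have distances $|x-hx'|$, and each $h\in H\setminus K$ occurs equally often. For $t\le1$ the random part of $x-hx'$ is $(2-(2-t)h)\eta$. The orthogonal matrix $h$ has the eigenvalue $-1$. So the singular values of $2-(2-t)h$ are at least $t$, and the largest is $4-t$. The interval $[0,1]$ therefore contributes at most
\[
\int_0^1w_3(0;4-t,t)\,dt\le\frac1{\sqrt8}\int_0^1\log\frac{8-2t}t\,dt\le\frac{1+\log7}{\sqrt8}<1.042.
\]
Put $r_h=|e-he'|\le\sqrt6<3$. Lemma \ref{basic} gives $\Omega_3(r_h;3,1)\le-0.623-1.028\,r_h^{-3/2}$. The mean of $r_h^2$ over $h$ is $3$, so the mean of $r_h^{-3/2}$ is at least $3^{-3/4}>0.438$. On average these pairs contribute less than $1.042-0.623-0.450<0$. So the mean excess is negative.

\subsection{The Body Is Pinned to a Line}\label{lines}

This is case 3, the situation of Remark \ref{fail}. Let $v$ be a unit vector on the axis of the half-turn. It does not lie on an axis of $K$. The group $H$ consists of rotations and contains $K$ with index two, so $(K,H)$ is $(D_l,D_{2l})$ or $(\mathcal T,\mathcal O)$.

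Write $e=cv+e_\perp$ and $\eta=\eta_vv+\eta_\perp$, with $e_\perp,\eta_\perp\perp v$. Normalize $s$ by
\begin{equation}\label{norm}
4c^2+|e_\perp|^2=3,
\end{equation}
and put
\[
x(t)=\begin{cases}\big(c+(3-t)\eta_v\big)v+t\,(e_\perp+\eta_\perp),&t\le1,\\[2pt]
t^{2/3}e+2\eta_vv+\eta_\perp,&t\geq1.\end{cases}
\]
Thus a segment of the line $\R v$ shortens and widens into a prolate shell with semi-axes $2,1,1$. The path is admissible. By (\ref{norm}) we have $\Ex|\dot x|^2=|e_\perp|^2+1=\frac43|e|^2$ on $[0,1]$, so the mean kinetic excess is zero.

For $0<u\le1$ and $m=\sqrt{1+3u^2}$, direct integration gives
\begin{equation}\label{f}
f(u):=\int_0^1\frac{dt}{\sqrt{t^2+(9-6t)u^2}}=\log\frac{1+u}u+\log\frac{1+m}{2+m}.
\end{equation}
The last term is a concave function of $u^2$, and it equals $-\frac12\log2$ at $u^2=\frac13$.

\subsubsection{The outer terms}
By (\ref{f}) and Jensen's inequality, the interval $[0,1]$ contributes at most
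\[
\int_0^1w_3(0;3-t,t)\,dt=\int_0^1f(u)\,du\le2\log2-\tfrac12\log2<1.04.
\]
Lemma \ref{om3} then gives $J(p)\le-0.57+0.09\,|e-p|^2$. The bodies of a $K$-orbit have equal masses, and their positions $p$ have sum zero. So the mean of $|e-p|^2$ over the orbit is $|e|^2+|p|^2\le6$, and the mean of $J(p)$ is at most $-0.03$.

\subsubsection{The inner terms}
Let $\omega$ be an axis of $K$ and put $b=|P_\omega v|>0$. For $t\le1$ the projected shell has eigenvalues $(t^2+(9-6t)b^2,\,t^2,\,0)$. So the interval $[0,1]$ contributes at most
\[
S(b)=\int_0^{\pi/2}f(b\cos\theta)\,d\theta.
\]

For $t\geq1$, put $r=|P_\omega e|$, $\hat e=P_\omega e/r$ and $X=3(v\cdot\hat e)^2\le3b^2$. The projected shell has eigenvalues $(1+3b^2,1,0)$, and $\hat e\cdot Q\hat e=1+X$. So Lemma \ref{compare} applies with $A^2=1+X$ and $B=1$. By (\ref{norm}) and the Cauchy--Schwarz inequality,
\[
r^2=\big(c\,v\cdot\hat e+e_\perp\cdot\hat e\big)^2\le3\Big(\tfrac14(v\cdot\hat e)^2+1-(v\cdot\hat e)^2\Big)=3-\tfrac34X.
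\]
Lemma \ref{om2} now gives
\[
J^*(\omega)<S(b)-1.65.
\]
It remains to show that the mean of $S(b)$ over the axes, with the weights in (\ref{inner}), is less than $1.65$.

In (\ref{f}), bound $\log(1+u)$ by its tangent at $u=\frac12$, and bound the last term by its tangent in the variable $u^2$ at $u^2=\frac13$. This gives $f(u)\le-\log u-0.317+\frac23u+0.129u^2$, and hence
\begin{equation}\label{S}
S(b)\le-\frac\pi2\log b+0.591+\frac23b+0.102\,b^2.
\end{equation}
In particular $S(1)<1.36$, $S(1/\sqrt2)<1.66$ and $S(1/\sqrt3)<1.88$.

\emph{The tetrahedral group.} We may take $v=(1,1,0)/\sqrt2$. The three coordinate axes have weight $\frac12$ each, and $b=1,\frac1{\sqrt2},\frac1{\sqrt2}$. The four diagonals have weight $\frac2{\sqrt3}$ each, and $b=1,1,\frac1{\sqrt3},\frac1{\sqrt3}$. The mean of $S$ is below $1.56$ on the first family and below $1.62$ on the second.

\emph{The dihedral group.} The vector $v$ is horizontal and bisects two adjacent axes. The vertical axis has $b=1$ and weight
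\[
C_l=\frac12\sum_{j=1}^{l-1}\csc\frac{j\pi}l.
\]
The $l$ horizontal axes have weight $\frac12$ each, and $b_j=\sin\frac{(2j+1)\pi}{2l}$ for $0\le j<l$. We have
\[
\prod_jb_j=2^{1-l},\qquad\sum_jb_j=\csc\frac\pi{2l}\le\frac{2l}\pi+0.15,\qquad\sum_jb_j^2=\frac l2.
\]
So (\ref{S}) gives $\sum_jS(b_j)\le2.156\,l-0.988$. We therefore need
$0.29\,C_l>0.253\,l-0.494$,
and this follows from
\begin{equation}\label{Cl}
C_l>0.875\,l-1.7.
\end{equation}
For $l=2,\dots,7$, the number $C_l$ is at least $0.5$, $1.15$, $1.91$, $2.75$, $3.65$, $4.60$ respectively, and (\ref{Cl}) holds. For $l\geq8$, use $\csc u>1/u$ for the terms $j=1,2$ and the equal terms $j=l-1,l-2$, and use $\csc u\geq1$ for the others. This gives $C_l>\frac{3l}{2\pi}+\frac{l-5}2$, which implies (\ref{Cl}).

Thus the sum (\ref{inner}) is negative for both groups, and so is the mean excess. This finishes case (II). Proposition \ref{key} is proved, and with it Theorems \ref{local} and \ref{main}. \qed

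\end{document}
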